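\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Hy}{\mathbb{H}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bd}{\partial_\infty}
\newcommand{\term}[1]{{\bf #1}}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\begin{document}

\title{Weighted divides and surface subgroups of Stein--Thompson groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Stein--Thompson groups are groups of piecewise linear homeomorphisms of the circle with prescribed rational slopes and break points.
We determine which of them contain a closed hyperbolic surface group with its boundary action: exactly those whose slope group is not cyclic.
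In particular, the group with slopes~$2^a3^b$ contains such a surface group, in contrast with Thompson's group~$T$, and it even contains one of every genus at least two.
The actions come from weighted systems of closed geodesics, and the slopes are obtained by solving a single Diophantine equation.
\end{abstract}

\maketitle

\section{Introduction}

The fundamental group of a closed oriented hyperbolic surface acts on the circle at infinity of the hyperbolic plane.
We call a group of homeomorphisms of the circle a \term{Fuchsian surface group} if it is topologically conjugate to such an action.
In~1987, Ghys discovered that there are Fuchsian surface groups made of piecewise linear maps~\cite{Ghys}.
His construction uses the section of the geodesic flow that Birkhoff and Fried associate to a system of closed geodesics~\cite{Birkhoff, Fried}, and the slopes are powers of the stretch factor of the first-return map, which is a quadratic irrational.
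These actions were further studied by Hashiguchi~\cite{Hashiguchi}.
Los and Viana Bedoya obtained piecewise linear actions from expanding maps of the circle, with slopes that are again powers of one algebraic integer~\cite{LV}.

The best known groups of piecewise linear maps have rational slopes.
They are Thompson's group~$T$ and its generalizations by Bieri and Strebel~\cite{BS} and by Stein~\cite{Stein}.
We write~$T(r;A,P)$ for the group acting on a circle of length~$r$ with break points in a module~$A$ and slopes in a group~$P$, see Section~\ref{S:defi}.
For integers $n_1,\dots,n_k\ge2$, the \term{Stein--Thompson group}~$T_{n_1,\dots,n_k}$ corresponds to $r=1$, $A=\Z[1/(n_1\cdots n_k)]$ and $P=\langle n_1,\dots,n_k\rangle$.
Thus $T=T_2$.

Do these groups contain surface groups?
The earlier results that we know of are obstructions.
It follows from the work of Ghys and Sergiescu that~$T$ contains no Fuchsian surface group~\cite{GS}, and Dinamarca, Escayola, Kim and Koberda recently studied further obstructions to piecewise linear actions on the circle~\cite{DEKK}.
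Liousse showed that groups with several independent slopes have richer dynamics than~$T$, for instance irrational rotation numbers~\cite{Liousse}.
However, we know of no earlier example of a closed hyperbolic surface group inside any Stein--Thompson group.
Our main result decides the existence of Fuchsian surface groups for all rational data.

\begin{theorem}\label{T:main}
Let $P$ be a subgroup of~$\Q_{>0}$, let $A\subset\Q$ be a $\Z[P]$-module and let $r\in A$ be positive.
Then $T(r;A,P)$ contains a Fuchsian surface group if and only if $P$ is not cyclic.
\end{theorem}

In particular, $T_{n_1,\dots,n_k}$ contains the fundamental group of a closed hyperbolic surface as soon as two of the~$n_i$ are multiplicatively independent.
The new part of Theorem~\ref{T:main} is the existence.
The obstruction for cyclic~$P$ follows from standard arguments, which we include; it concerns Fuchsian actions, and we make no claim about other embeddings in that case.

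In general the genus cannot be prescribed, because it has to satisfy a congruence, see Remark~\ref{R:congruence}.
For the first group with two independent slopes there is no restriction.

\begin{theorem}\label{T:23}
The group $T_{2,3}$ contains a Fuchsian surface group of every genus~$g\ge2$.
\end{theorem}

Both existence statements are deduced from the following criterion, which is valid for real slopes.

\begin{theorem}\label{T:criterion}
Let $g\ge2$, and let $Q,s,s'>1$ and $q_1,\dots,q_g>0$ be real numbers such that
\begin{equation}\label{E:main}
\sum_{j=1}^g\frac{q_j+Q/q_j-2}{Q-1}+(g-1)\Big(\frac1{s-1}+\frac1{s'-1}\Big)=1.
\end{equation}
Then there is a piecewise linear Fuchsian surface group of genus~$g$ whose slopes lie in the group generated by $Q,s,s',q_1,\dots,q_g$.
\end{theorem}

When $s=s'=Q$, Equation~\eqref{E:main} becomes $\sum_j(q_j+Q/q_j)=Q+1$.
Theorem~\ref{T:23} then comes from the identity
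\[(2+12)+(3+8)=24+1.\]

As in Ghys's example, the actions are attached to a system of closed geodesics.
The point is to give separate weights to the two sides of each geodesic.
This lets the~$q_j$ vary without changing the denominators in~\eqref{E:main}, and so the equation can be solved in a prescribed multiplicative group.

Section~\ref{S:defi} introduces weighted divides.
In Section~\ref{S:action} we turn them into piecewise linear actions, and in Section~\ref{S:family} we describe the family that gives Theorems~\ref{T:23} and~\ref{T:criterion}.
The two directions of Theorem~\ref{T:main} are proved in Sections~\ref{S:arithmetic} and~\ref{S:cyclic}.
We end with some questions in Section~\ref{S:questions}.

\section{Definitions}\label{S:defi}

\subsection{Groups of piecewise linear maps}
Let $P$ be a subgroup of~$\R_{>0}$, and let $\Z[P]$ be the subring of~$\R$ that it generates.
Let $A\subset\R$ be a $\Z[P]$-module and let $r\in A$ be positive.
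The group~$T(r;A,P)$ consists of the orientation-preserving piecewise linear homeomorphisms of~$\R/r\Z$ that preserve~$A/r\Z$, have slopes in~$P$, and have finitely many break points, all of them in~$A/r\Z$.

We need the following special case of a result of Bieri and Strebel~\cite{BS}.

\begin{lemma}\label{L:length}
Suppose that $p\in P$, $p>1$, and that $r'>r$ satisfies $r'-r\in(p-1)A$.
Then $T(r';A,P)$ and $T(r;A,P)$ are conjugate by a piecewise linear homeomorphism.
\end{lemma}

\begin{proof}
The module~$A$ is dense in~$\R$, so $r'-r=(p-1)(a_1+\dots+a_l)$ with $a_i\in A$ and $0<a_i<r$.
Stretching the arc~$[0,a_i]$ by the factor~$p$ increases the length of the circle by~$(p-1)a_i$.
The composition of these $l$ stretchings is the required conjugacy.
\end{proof}

\subsection{Right-angled divides}
Let $\Sigma=\Gamma\backslash\Hy^2$ be a closed oriented hyperbolic surface.
Borrowing A'Campo's word~\cite{ACampo}, we call \term{right-angled divide} a finite union of closed geodesics that cross orthogonally and cut~$\Sigma$ into discs.
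Their lifts to~$\Hy^2$ are the \term{walls}.
The walls cut~$\Hy^2$ into compact right-angled polygons, the \term{chambers}.
By a \term{half-plane} we always mean one bounded by a wall.
For a half-plane~$H$, we denote by~$H^*$ the opposite one and by~$\bd H$ its closed arc at infinity.
The set~$E$ of endpoints of walls is dense in~$\bd\Hy^2$.
Distinct walls have no common endpoint, since they are axes of elements of~$\Gamma$.

A shortest segment joining two non-adjacent sides of a chamber is orthogonal to both, because no angle of the chamber is obtuse.
Hence:
\begin{itemize}
\item[$(\perp)$] the walls containing two non-adjacent sides of a chamber are disjoint, and their common perpendicular segment lies in the chamber.
\end{itemize}

Let $C$ be a chamber, and let $H_1,\dots,H_n$ be the half-planes lying beyond its sides, in cyclic order.
The $2n$ endpoints of their walls are the \term{marks} of~$C$.
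The arcs~$\bd H_i$ cover the circle, consecutive ones overlap, and non-consecutive ones are disjoint by~$(\perp)$.
Thus the marks cut~$\bd\Hy^2$ into $2n$ \term{arcs of~$C$}.
These are the \term{corner arcs} $\bd H_i\cap\bd H_{i+1}$ and the \term{side arcs}, which are the closures of the sets $\bd H_i\setminus(\bd H_{i-1}\cup\bd H_{i+1})$.

\subsection{Weights}

\begin{definition}\label{D:weight}
A \term{weight} on a right-angled divide is a $\Gamma$-invariant function~$p$ from the set of half-planes to~$(1,\infty)$.
The \term{mass} of a half-plane~$H$ is
\[m(H)=\frac{p(H^*)-1}{p(H)p(H^*)-1}\in(0,1).\]
The weight is \term{balanced} if, for every chamber, the masses $m_i=m(H_i)$ satisfy
\begin{equation}\label{E:balance}
\sum_{i=1}^n m_i-\sum_{i=1}^n m_im_{i+1}=1
\qquad\text{and}\qquad
m_{i-1}+m_{i+1}<1\ \text{ for all } i.
\end{equation}
\end{definition}

A weight amounts to one number for each side of each geodesic of the divide, so it takes finitely many values.
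The masses are defined so that
\begin{equation}\label{E:slope}
1-m(H^*)=p(H)\,m(H).
\end{equation}

\begin{remark}
The linear structure that we are going to define may be viewed as a Patterson--Sullivan measure for the weighted count of walls, compare with~\cite{Coornaert}.
For a reflection group, the equality in~\eqref{E:balance} is the condition for a pole of the growth series in several variables~\cite[Chapter~17]{Davis}.
We use neither of these facts.
\end{remark}

\section{The piecewise linear action of a balanced weight}\label{S:action}

This section is devoted to the following statement.

\begin{proposition}\label{P:action}
Let $p$ be a balanced weight with values in a subgroup~$P$ of~$\R_{>0}$.
Let $A$ be a $\Z[P]$-module containing a number $L>0$, all the numbers~$L\,m(H)$, and the numbers $L\,m(H)m(H')$ for all half-planes $H,H'$ whose walls cross.
Then the action of~$\Gamma$ on~$\bd\Hy^2$ is topologically conjugate to an action by elements of~$T(L;A,P)$.
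\end{proposition}

After rescaling, we may assume $L=1$.

\subsection{One circle for every chamber}
To a chamber~$C$ we associate an oriented metric circle~$S_C$.
It has one marked point for each mark of~$C$, in the same cyclic order, and the corner and side arcs are given the lengths
\[m_im_{i+1}\qquad\text{and}\qquad m_i(1-m_{i-1}-m_{i+1}),\]
respectively.
By~\eqref{E:balance}, these lengths are positive and their sum is~$1$.
The arc corresponding to~$\bd H_i$ has length~$m_i$.

Let $C$ and $C'$ be adjacent chambers, with $C\subset H^*$ and $C'\subset H$.
The \term{transition} $S_C\to S_{C'}$ is the orientation-preserving homeomorphism that matches the two endpoints of the wall of~$H$ and is linear on the two arcs between them.
By~\eqref{E:slope}, it has slope~$p(H)$ on the arc of~$H$ and slope~$1/p(H^*)$ on the arc of~$H^*$.

The chambers~$C$ and~$C'$ have two more walls in common, namely those through the ends of their common side.

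\begin{lemma}\label{L:transition}
The transition also matches the endpoints of these two walls.
The composition of the four transitions around a vertex is the identity.
\end{lemma}

\begin{proof}
Let $K$ be the half-plane bounded by one of the two walls and containing neither~$C$ nor~$C'$.
Let $\xi$ be the endpoint of the wall of~$H$ that lies in~$\bd K$.
In~$S_C$, the point~$\xi$ cuts the arc of~$K$ into two parts, of lengths $m(K)m(H)$ and $m(K)(1-m(H))$.
So the arc of~$K$ occupies the proportion~$m(K)$ of the arc of~$H$ and the same proportion of the arc of~$H^*$, both measured from~$\xi$.
The same description holds in~$S_{C'}$.
As the transition is linear on these two arcs, it matches the endpoints of the wall of~$K$.

The two walls through a vertex cut the circle of each of the four surrounding chambers into four arcs.
By the first part, each of the four transitions maps these arcs linearly onto the corresponding ones.
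Their composition is therefore the identity.
\end{proof}

Since $\Hy^2$ is simply connected, Lemma~\ref{L:transition} shows that the transitions identify all the~$S_C$ with a single oriented circle~$S$.
We regard each~$S_C$ as a chart on~$S$.
Any two chambers having a side on a given wall are connected through chambers having a side on that wall.
So, again by the lemma, the marked points define a map
\[\mu:E\to S.\]

An element~$\gamma\in\Gamma$ induces isometries $S_C\to S_{\gamma C}$ that respect marked points and commute with the transitions.
This defines an action of~$\Gamma$ on~$S$ for which $\mu$ is equivariant.

Identify each~$S_C$ with~$\R/\Z$, with the origin at a marked point.
Then all marked points lie in~$A/\Z$.
Hence the transitions and the above isometries are elements of~$T(1;A,P)$.
Read in the chart of a base chamber~$C_0$, every element of~$\Gamma$ is a finite composition of such maps, so it belongs to~$T(1;A,P)$.

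\subsection{The conjugacy}
To prove Proposition~\ref{P:action}, it remains to show that $\mu$ extends to a homeomorphism $\bd\Hy^2\to S$.
We subdivide the two circles simultaneously, in the manner of Bowen and Series~\cite{BowenSeries}.

A \term{cell} is a pair~$(C,J)$, where $J$ is an arc of the chamber~$C$.
Its \term{copy} is the corresponding arc of $S_C=S$.
For every cell, choose a half-plane~$H$ beyond a side of~$C$ such that $J\subset\bd H$, and let $C'$ be the chamber across this side.
The ends of~$J$ are endpoints of the wall of~$H$ or of its two neighbours around~$C$, so they are marks of~$C'$.
Thus $J$ is a union of arcs~$J'$ of~$C'$, and we call the cells~$(C',J')$ the \term{children} of~$(C,J)$.
By Lemma~\ref{L:transition}, the copy of~$(C,J)$ is the union of the copies of its children, in the same order.

Start with the cells of~$C_0$, which form generation~$0$.
The cells of generation~$k$ subdivide~$\bd\Hy^2$, and their copies subdivide~$S$ in the same cyclic order.
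If $E_k\subset E$ denotes the set of division points, then $E_k\subset E_{k+1}$, and $\mu$ is injective and preserves the cyclic order on~$E_k$.
With the notation above, the transition $S_C\to S_{C'}$ expands the copy of~$(C,J)$ by the factor~$p(H)$.
Hence, in the chart~$S_{C_0}$, the copies of generation~$k$ have length at most~$(\min p)^{-k}$.
It follows that $\mu(\bigcup_kE_k)$ is dense in~$S$.

\begin{lemma}\label{L:all}
We have $\bigcup_kE_k=E$.
\end{lemma}

\begin{proof}
Suppose that an endpoint~$\xi$ of a wall~$W$ lies in no~$E_k$.
Then there is a sequence of cells~$(C_k,J_k)$, each one a child of the previous one, with $\xi$ in the interior of every~$J_k$.
Let $W_k$ be the wall between $C_k$ and~$C_{k+1}$.
The point~$\xi$ is not an endpoint of~$W_k$, and it lies on the side of~$C_{k+1}$.
So the sequence of chambers never crosses a wall twice, and every~$W_k$ separates $C_0$ from~$\xi$.

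Consider a path that goes from the interior of~$C_0$ to~$W$ and then follows~$W$ towards~$\xi$.
It meets every~$W_k$.
As the family of walls is locally finite, $W_k$ crosses~$W$ for all large~$k$.
For such~$k$, the walls $W_k$ and~$W_{k+1}$ are both orthogonal to~$W$.
Hence they are disjoint and contain non-adjacent sides of~$C_{k+1}$.
By~$(\perp)$, a segment of~$W$ lies in~$C_{k+1}$, so $W$ contains a side of this chamber.
Then $\xi$ is a mark of~$C_{k+1}$ and cannot be interior to~$J_{k+1}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:action}]
By Lemma~\ref{L:all} and the discussion before it, $\mu$ is a bijection between dense subsets of $\bd\Hy^2$ and of~$S$ that preserves the cyclic order.
It therefore extends to a homeomorphism, which is equivariant by continuity.
\end{proof}

\section{A family of divides and the proofs of Theorems~\ref{T:23} and~\ref{T:criterion}}\label{S:family}

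\subsection{The divide}
Let $g\ge2$.
Take a regular right-angled hyperbolic $4g$-gon whose sides are labelled
\[V_1,U_1,V_2,U_2,\dots,V_{2g},U_{2g}\]
in cyclic order, with indices modulo~$2g$.
For $j=1,\dots,g$, glue $U_{2j-1}$ to~$U_{2j}$ so that the two ends of~$V_{2j}$ are identified.
The result is a sphere with $g+1$ geodesic boundary components: one for each even side~$V_{2j}$, and one formed by all the odd sides~$V_{2j-1}$.
Its double~$\Sigma$ is a closed hyperbolic surface of genus~$g$, made of two polygons that we colour black and white.

The sides of the polygons form a right-angled divide on~$\Sigma$.
It consists of the $g+1$ former boundary components and of $g$ further geodesics.
The $j$th of the latter has the black and the white side~$U_{2j-1}$ on one side, and the black and the white side~$U_{2j}$ on the other.

\subsection{The weight}
We prove Theorem~\ref{T:criterion} in a form that also records the break points.

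\begin{proposition}\label{P:criterion}
Let $g,Q,s,s',q_1,\dots,q_g$ be as in Theorem~\ref{T:criterion}, and let $P$ be a group containing $Q,s,s'$ and the~$q_j$.
Set
\[u_{2j-1}=\frac{q_j-1}{Q-1},\quad u_{2j}=\frac{Q/q_j-1}{Q-1},\quad v=\frac{s-1}{ss'-1},\quad v'=\frac{s'-1}{ss'-1}.\]
If $L>0$ and $A$ is a $\Z[P]$-module containing $L$, $Lv$, $Lv'$ and all the numbers $Lu_i$, $Lu_iv$, $Lu_iv'$, then $T(L;A,P)$ contains a Fuchsian surface group of genus~$g$.
\end{proposition}

\begin{proof}
As $q_j+Q/q_j\ge2\sqrt Q>2$, all terms on the left of~\eqref{E:main} are positive.
Hence $q_j+Q/q_j<Q+1$, that is, $1<q_j<Q$.
Moreover, the sum $\sigma=u_1+\dots+u_{2g}$ is smaller than~$1$.

Give the weight~$Q/q_j$ to the half-planes beyond the sides~$U_{2j-1}$, and the weight~$q_j$ to those beyond the sides~$U_{2j}$.
Give the weight~$s'$ to the half-planes beyond the black odd and the white even sides~$V_i$, and the weight~$s$ to those beyond the remaining sides~$V_i$.
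These values are constant along each side of each geodesic, so they define a weight.

In both polygons, the mass beyond~$U_i$ is~$u_i$, and the masses beyond the~$V_i$ are alternately $v$ and~$v'$.
Their sum $\tau=v+v'$ satisfies
\[1-\tau=\frac{(s-1)(s'-1)}{ss'-1}>0,\qquad \frac{\tau}{1-\tau}=\frac1{s-1}+\frac1{s'-1}.\]
The inequalities in~\eqref{E:balance} follow from $\sigma<1$ and $\tau<1$.
The equality reads $\sigma+g\tau-\sigma\tau=1$, or equivalently
\[\sigma+(g-1)\frac{\tau}{1-\tau}=1.\]
This is~\eqref{E:main}.
So the weight is balanced, and Proposition~\ref{P:action} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:23}]
Take $g=2$, $Q=s=s'=24$, $q_1=2$ and $q_2=3$.
Then
\[(u_1,u_2,u_3,u_4)=\Big(\frac1{23},\frac{11}{23},\frac2{23},\frac7{23}\Big),\qquad v=v'=\frac1{25},\]
and \eqref{E:main} is the equality $\frac{21}{23}+\frac2{23}=1$.
Proposition~\ref{P:criterion} with $L=23\cdot25=575$ gives a Fuchsian surface group of genus~$2$ in $T(575;\Z[1/6],\langle2,3\rangle)$.
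By Lemma~\ref{L:length} with $p=2$, this group is conjugate to~$T_{2,3}$.
Subgroups of finite index give all the other genera.
\end{proof}

\subsection{Examples}\mbox{}

\smallskip
\noindent{\bf Example 1:}
The group of genus~$2$ just obtained is easy to write down.
On~$\R/575\Z$, the arcs beyond the eight sides of the black octagon are
\begin{align*}
V_1&=[0,23], & U_1&=[22,47], & V_2&=[46,69], & U_2&=[58,333],\\
V_3&=[322,345], & U_3&=[343,393], & V_4&=[391,414], & U_4&=[407,582].
\end{align*}
Let $\rho_i$ be the orientation-reversing involution that exchanges $V_i$ and its complement linearly.
Let $a$ be the orientation-preserving map that sends $U_1$ onto the complement of~$U_2$ with slope~$12$, and the complement of~$U_1$ onto~$U_2$ with slope~$1/2$.
Define $b$ in the same way from $U_3$ and~$U_4$, with slopes $8$ and~$1/3$.
Then
\[a\rho_1a^{-1}=\rho_3,\qquad a\rho_2a^{-1}=\rho_2,\qquad b\rho_3b^{-1}=\rho_1,\qquad b\rho_4b^{-1}=\rho_4.\]
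These six maps, each with two linear pieces, represent the reflections in the sides~$V_i$ and the pairings of the sides~$U_i$.
The orientation-preserving elements of the group that they generate form our surface group.

\smallskip
\noindent{\bf Example 2:}
Take $Q=s=s'=\lambda^2$ and $q_1=\dots=q_g=\lambda$.
Equation~\eqref{E:main} becomes $\lambda+\lambda^{-1}=2g$.
We obtain actions whose slopes are powers of a quadratic unit, as in Ghys's construction.

\section{Non-cyclic slope groups}\label{S:arithmetic}

The group~$\Q_{>0}$ is free abelian, so a non-cyclic subgroup contains two multiplicatively independent elements.
The existence part of Theorem~\ref{T:main} is therefore contained in the following statement.

\begin{theorem}\label{T:existence}
Let $P$ be a subgroup of~$\R_{>0}$ that contains two multiplicatively independent rational numbers.
Then every group~$T(r;A,P)$ contains a Fuchsian surface group.
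\end{theorem}

\subsection{An additive lemma}
Fix multiplicatively independent rationals $t_0,y_0>1$ in~$P$.
Let $N$ be the product of the primes at which $t_0$ or~$y_0$ has nonzero valuation, and let
\[R=\Z[1/N]=\Z[t_0^{\pm1},y_0^{\pm1}]\subset\Z[P].\]
Let $e\ge1$ be the numerator of~$t_0-1$, so that $e\in(t_0-1)R$.
Set
\[t=t_0^{\,e},\qquad \delta=\frac{(t-1)(t^2-1)}{t}\in R.\]
The ring~$R/\delta R$ is finite, so some power $y>1$ of~$y_0$ is congruent to~$1$ modulo~$\delta R$.
On the group $P_0=\langle t,y\rangle$ we consider the function
\[h(x)=\frac{x+t/x-1-t}{\delta}.\]
It satisfies $h(1)=0$ and $h(t^2)=1$.
It also takes its values in~$R$.
Indeed, modulo~$\delta R$ we may replace $x=t^ay^b$ by~$t^a$ in the numerator, and
\[t^a+t^{1-a}-1-t=t^{1-a}(t^a-1)(t^{a-1}-1)\]
lies in~$\delta R$ because one of $a$ and $a-1$ is even.

In this section, implied constants depend only on $t_0$ and~$y$.

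\begin{lemma}\label{L:sum}
There is a constant~$K$ such that, for every integer $k\ge1$, every $Z\in N^{-k}\Z$ with $Kk\le Z\le N^k$ is a sum of $O(k)$ values of~$h$ on~$P_0$, with repetitions allowed.
\end{lemma}

\begin{proof}
We first show how to remove denominators with terms of bounded size.
The number $\theta=\log t/\log y$ is irrational.
For $i\ge1$, set $z_i=t^iy^{-\lfloor i\theta\rfloor}$.
Then $1\le z_i<y$, so the numbers~$h(z_i)$ are bounded.

Let $\ell$ be a prime dividing~$N$ and let $\nu_\ell$ be the associated valuation.
We have $\nu_\ell(z_i)=c_\ell\,i+O(1)$, where $c_\ell=\nu_\ell(t)-\theta\,\nu_\ell(y)$.
This number is not zero, since $\theta$ is irrational and the two valuations do not both vanish.
Hence $\nu_\ell(h(z_i))=-|c_\ell|\,i+O(1)$ for all large~$i$.
The subgroup of~$\Q$ generated by $1,h(z_1),\dots,h(z_i)$ is therefore of the form~$D_i^{-1}\Z$, where the integer~$D_i$ has only prime factors dividing~$N$ and
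\[\nu_\ell(D_i)=|c_\ell|\,i+O(1).\]
With $D_0=1$, the integers~$D_i/D_{i-1}$ are thus bounded, and $N^k$ divides~$D_i$ for some $i=O(k)$.

Every element of~$D_i^{-1}\Z$ is congruent modulo~$D_{i-1}^{-1}\Z$ to~$n\,h(z_i)$ for some integer $0\le n<D_i/D_{i-1}$.
By descending induction on~$i$, we obtain a constant~$K_1$ with the following property.
\begin{itemize}
\item[$(*)$] Every element of~$N^{-k}\Z$ is congruent modulo~$\Z$ to a sum of $O(k)$ values of~$h$, and this sum has absolute value at most~$K_1k$.
\end{itemize}

Now let $Z$ be as in the statement, with $K\ge0$ still to be chosen.
The sequence~$h(t^a)$, $a\ge2$, starts with~$1$, is increasing, and is asymptotic to~$t^a/\delta$.
In particular, the ratios of consecutive terms are bounded.
The greedy algorithm thus writes $Z-Kk$ as a sum of $O(k)$ terms~$h(t^a)$ with $a=O(k)$, plus a remainder in~$[0,1)$.
Subtracting these terms from~$Z$ leaves a number
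\[Z'\in[Kk,Kk+1)\cap N^{-K_2k}\Z,\]
where the integer~$K_2$ does not depend on~$K$.
Choose $K=K_1K_2$.
By~$(*)$, subtracting $O(k)$ further values of~$h$ from~$Z'$ leaves an integer between $0$ and~$2Kk+1$.
This integer is a sum of $O(k)$ copies of $h(t^2)=1$.
\end{proof}

\subsection{Solving the equation}

\begin{proof}[Proof of Theorem~\ref{T:existence}]
Let $D$ be a positive integer in~$\delta R$, and let $k$ be a large multiple of~$e$.
Set
\[g=Dk^2+1,\qquad s=t_0^{\,2k+1},\qquad s'=Q=s^e=t^{2k+1},\]
and let $w=(Q-1)/(s-1)=1+s+\dots+s^{e-1}$, which lies in~$R$.
After multiplication by~$Q-1$, Equation~\eqref{E:main} becomes
\[\sum_{j=1}^g(q_j+Q/q_j)=Q+1-(g-1)(w-1).\]
We look for a solution of the form $q_j=t^kx_j$ with $x_j\in P_0$.
We have
\[q_j+Q/q_j=t^k\big(\delta h(x_j)+1+t\big),\qquad Q+1=t^k\big(\delta h(t^{k+1})+1+t\big).\]
So the equation to be solved is $\sum_{j=1}^gh(x_j)=Z$, where
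\[Z=h(t^{k+1})-\frac{g-1}{\delta}\big(1+t+t^{-k}(w-1)\big).\]

Since $g-1\in\delta R$, the number~$Z$ lies in~$R$, and more precisely in~$N^{-O(k)}\Z$.
Since $t^{-k}w=O(t^k/s)$ and $s$ grows exponentially with~$k$, the number~$Z$ is asymptotic to~$t^{k+1}/\delta$.
For $k$ large, we may thus apply Lemma~\ref{L:sum} with a fixed multiple of~$k$ in place of~$k$.
It expresses $Z$ as a sum of $O(k)$ values of~$h$.
For $k$ large these are fewer than $g$ terms, and we complete them with copies of $h(1)=0$.
This solves~\eqref{E:main} in~$P$.

It remains to adjust the length of the circle.
Consider the following two elements of~$R$:
\[\alpha=\frac{Q-1}{t-1}=1+t+\dots+t^{2k},\qquad \beta=\frac{ss'-1}{s-1}=1+s+\dots+s^{e}.\]
Every element of~$P_0$ is congruent to~$1$ modulo~$(t-1)R$, so $\alpha u_i\in R$ for all~$i$.
Also $\beta v=1$ and $\beta v'=w$.
As $rR\subset A$, the hypotheses of Proposition~\ref{P:criterion} hold for $L=\alpha\beta r$.
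Hence $T(L;A,P)$ contains a Fuchsian surface group.

Finally, modulo~$(t_0-1)R$ we have $t\equiv s\equiv1$ and $e\equiv k\equiv0$.
Therefore $\alpha\equiv2k+1\equiv1$ and $\beta\equiv e+1\equiv1$, so that $L-r\in(t_0-1)A$.
By Lemma~\ref{L:length}, the group~$T(L;A,P)$ is conjugate to~$T(r;A,P)$.
\end{proof}

\begin{remark}\label{R:congruence}
Let $I$ be the ideal of~$\Z[P]$ generated by the numbers $p-1$ for $p\in P$.
If $f$ is a lift to~$\R$ of an element of~$T(r;A,P)$, the class of $f(a)-a$ in~$A/IA$ does not depend on~$a\in A$.
This class defines a homomorphism from the group of all lifts to the abelian group~$A/IA$.
For a Fuchsian surface group of genus~$g$, the Euler number is~$\pm(2g-2)$, so the translation by~$(2g-2)r$ is a product of commutators of lifts.
Hence $(2g-2)r\in IA$.
For~$T_{n_1,\dots,n_k}$, this says that $\gcd(n_1-1,\dots,n_k-1)$ divides~$2g-2$.
In particular, no single genus works for all the groups in Theorem~\ref{T:existence}.
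\end{remark}

\section{Cyclic slope groups and the proof of Theorem~\ref{T:main}}\label{S:cyclic}

We treat non-integral and integral slopes separately.

\begin{lemma}\label{L:integer}
If a piecewise linear Fuchsian surface group~$\Gamma$ has slopes in~$\langle\lambda\rangle$, with $\lambda>1$, then $\lambda$ is an algebraic integer.
\end{lemma}

\begin{proof}
Let $F$ be the set of points fixed by some nontrivial element of~$\Gamma$.
We first move all break points into~$F$.
For $\gamma\in\Gamma$, let $j_\gamma(x)\in\Z$ be the jump of $\log_\lambda\gamma'$ at~$x$.
Restricted to an orbit outside~$F$, the map $\gamma\mapsto j_\gamma$ is a cocycle with values in~$\Z\Gamma$, and it vanishes for all but finitely many orbits.
As $\Gamma$ has one end, $H^1(\Gamma;\Z\Gamma)=0$.
So there is a finitely supported integer function~$j$ with $j_\gamma(x)=j(x)-j(\gamma x)$ for all $x\notin F$.
By choosing its value at one point of~$F$, we may assume that $j$ has sum zero.
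Then $j$ is the jump function of a piecewise linear homeomorphism onto another circle, with slopes in~$\langle\lambda\rangle$.
After conjugating by it, all break points lie in~$F$.

Besides its linear metric, the circle carries a visual metric, given by the conjugacy with~$\bd\Hy^2$.
Cover the circle by finitely many closed arcs~$I_i$ with ends in~$F$, such that some $\gamma_i\in\Gamma$ strictly expands the visual metric on a neighbourhood of~$I_i$.
Let $B$ be the smallest set that contains the ends of the~$I_i$ and the break points of the~$\gamma_i$, and that satisfies $\gamma_i(B\cap I_i)\subset B$ for all~$i$.

We claim that $B$ is finite.
Each $x\in F$ is an endpoint of a unique axis; let $d(x)$ be the visual distance between the two endpoints of this axis.
There is $\varepsilon>0$ such that $d(\gamma_ix)\ge\min(d(x),\varepsilon)$ for all $x\in F\cap I_i$.
So $d$ is bounded away from zero on~$B$, and the corresponding axes all meet a compact subset of~$\Hy^2$.
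As they lie in finitely many $\Gamma$-orbits, the claim follows.

The set~$B$ cuts the circle into arcs $J_1,\dots,J_n$.
Each~$J_a$ lies in some~$I_i$, and $\gamma_i$ maps it linearly, with a slope~$\lambda^{k_a}$, onto a union of arcs~$J_b$.
Set $M_{ab}=\lambda^{-k_a}$ if $J_b$ occurs in this union, and $M_{ab}=0$ otherwise.
The vector of linear lengths of the arcs is fixed by~$M$, so $\det(\mathrm{Id}-M)=0$.

A cycle in the graph of~$M$ gives a subarc of some~$J_a$ that is mapped linearly onto~$J_a$.
The subarc is proper, because the visual metric is expanded.
So the product of the entries of~$M$ along the cycle is a negative power of~$\lambda$.
Expanding the determinant over collections of disjoint cycles, we get $1+\sum_{k\ge1}c_k\lambda^{-k}=0$, with finitely many nonzero integers~$c_k$.
\end{proof}

For integral slopes we use the work of Benjamini, Schramm and Tim\'ar on the separation profile~\cite{BST}.
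This invariant of graphs of bounded degree is monotone under Lipschitz maps whose fibres have bounded cardinality.
It is bounded for trees, and it grows logarithmically for graphs quasi-isometric to~$\Hy^2$.
So there is no such map from a Cayley graph of a closed hyperbolic surface group to a tree of bounded degree.

\begin{proof}[Proof of Theorem~\ref{T:main}]
If $P$ is not cyclic, we apply Theorem~\ref{T:existence}.
If $P$ is trivial, the group~$T(r;A,P)$ is abelian.
Suppose that $P=\langle\lambda\rangle$ with $\lambda>1$ rational, and that $T(r;A,P)$ contains a Fuchsian surface group~$\Gamma$.
By Lemma~\ref{L:integer}, the number~$\lambda$ is an integer.

Fix a finite symmetric generating set of~$\Gamma$.
Since $A\subset\Q$, we may rescale the circle so that $r$ is an integer and every linear piece of every generator has the form $x\mapsto\lambda^ax+b$ with $a,b\in\Z$.
Consider the graph whose vertices are the irrational points of~$\R/\Z$, with an edge between $z$ and~$\lambda z$.
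It has bounded degree.
It is a forest, because multiplication by~$\lambda$ has no irrational periodic point.

Let $x\in\R/r\Z$ be irrational.
An element of~$\Gamma$ that fixes~$x$ is the identity near~$x$, hence it is trivial, since $\Gamma$ is Fuchsian.
So the map sending $\gamma$ to $\gamma x$ modulo~$\Z$ is at most $r$-to-one.
By the form of the generators, it is a Lipschitz map from a Cayley graph of~$\Gamma$ to one tree of the forest.
This contradicts~\cite{BST}.
\end{proof}

\section{Questions}\label{S:questions}

The genus produced by the proof of Theorem~\ref{T:existence} is large, and the only constraint that we know is the congruence of Remark~\ref{R:congruence}.

\begin{question}
For a non-cyclic group $P\subset\Q_{>0}$, what are the genera of the Fuchsian surface groups in~$T(r;A,P)$?
\end{question}

Theorem~\ref{T:23} answers this for~$T_{2,3}$.
It implies that every cocompact Fuchsian group has a subgroup of finite index that is conjugate into~$T_{2,3}$.

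\begin{question}
Is every cocompact Fuchsian group, for instance the $(2,3,7)$ triangle group, topologically conjugate to a subgroup of~$T_{2,3}$?
\end{question}

For subgroups of~$\Q_{>0}$, our results show that a Fuchsian surface group with rational break points exists exactly when Equation~\eqref{E:main} has a solution in the slope group.

\begin{question}
Let $P\subset\R_{>0}$ contain the slopes of a piecewise linear Fuchsian surface group.
Does Equation~\eqref{E:main} have a solution in~$P$ for some $g\ge2$?
\end{question}

\end{document}
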